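\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\Sal}{\operatorname{Sal}}
\newcommand{\Liv}{\operatorname{Liv}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exam}[teo]{Example}
\newtheorem{obs}[teo]{Remark}

\title{Homology and finite generation of Artin kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
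We compute the homology of every infinite cyclic cover of the Salvetti complex of an Artin-Tits group, over any field, as a module over the Laurent polynomial ring. This gives the homology of Artin kernels, and optimal bounds for their Jordan blocks in characteristic zero. We also show that the $\Sigma^1$-conjecture, which predicts when these kernels are finitely generated, is false for even groups of FC-type and true for all groups with no label $4$.
\end{abstract}

\section{Introduction}
An Artin-Tits group $A_\Gamma$ is defined by a labeled graph $\Gamma$, and one would like to read the properties of its subgroups from that graph. A natural test case is the kernel $A^\chi_\Gamma$ of an epimorphism $\chi:A_\Gamma\to\ZZ$, called an \emph{Artin kernel}. Bestvina-Brady groups and commutator subgroups of braid groups are examples. The homology of $A^\chi_\Gamma$ with coefficients in a field $\KK$ is a module over $\Lambda=\KK[t^{\pm1}]$.

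For right-angled groups this module was studied in \cite{PS,ACLM}. For the character that sends every generator to $1$, in characteristic zero, it was studied by means of weighted simplicial complexes in \cite{SV,PaSa}. Blasco-Garc\'ia, Cogolludo-Agust\'in and Mart\'inez-P\'erez \cite[Theorem 5.7]{BCM} determined it under four hypotheses: $\Gamma$ is even, $\Gamma$ is of FC-type, $\KK$ has characteristic zero, and $\chi$ is non-resonant, meaning that it vanishes on no standard generator. Later work weakened these hypotheses for the free part. Its rank is given in \cite{BCM2} for even groups of FC-type. For more general groups, Escart\'in-Ferrer and Mart\'inez-P\'erez \cite{EM} approach it through a spectral sequence, which they show to collapse under extra conditions.

The purpose of this paper is to remove all four hypotheses, for the torsion as well as for the free part. The computation takes place in the Salvetti complex. It gives the homology of the kernel whenever that complex is aspherical, which is a published theorem for all even groups \cite{Ch} and is proved for all Artin-Tits groups in the recent preprint \cite{OAI}. Nothing else here depends on \cite{OAI}.

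The paper is organized as follows. The complex $\cF$ of spherical subsets and the equivariant chain complex are recalled in \S\ref{sec:prelim}. In \S\ref{sec:complex} we attach to each simplex an integer, its \emph{resonance order}, which filters $\cF$ by subcomplexes $\cF^\nu$ and splits the equivariant complex as a direct sum. Our main result, Theorem~\ref{thm:main}, states that for all $\Gamma$, $\chi$ and $\KK$
\begin{equation}\label{eq:main}
H_{k+1}(A^\chi_\Gamma;\KK)\cong\Lambda^{r_k}\oplus\bigoplus_{f\in\TT}\bigoplus_{j\geq1}\left(\frac{\Lambda}{f^j}\right)^{n_{k,j}(f)},
\qquad r_k=\sum_{\nu\geq0}\dim_\KK\tilde H_k(\cF^\nu,\cF^{\nu-1}).
\end{equation}
Here $\TT$ is an explicit finite set of irreducible polynomials, and the $n_{k,j}(f)$ are given by a closed formula in the ranks of maps induced by inclusions of subcomplexes of $\cF$. The free part is made more explicit in \S\ref{sec:free}. In \S\ref{sec:torsion} we prove that, in characteristic zero, the bound $k+2$ of \cite{ACLM,BCM} for the size of Jordan blocks holds for all groups and characters. For the eigenvalue $1$ it improves to $\lfloor(k+3)/2\rfloor$, and both bounds are attained for every $k\geq 0$ (Theorem~\ref{thm:jordan}).

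Finally, \S\ref{sec:fg} deals with finite generation, which $H_1(A^\chi_\Gamma;\KK)$ does not always decide. The $\Sigma^1$-conjecture of Almeida and Kochloukova \cite{AK} proposes a criterion in terms of the living subgraph. It is known for graphs of circuit rank at most two \cite{MMV,AK,Al} and under various conditions on the cycles of $\Gamma$ or the prime divisors of its labels \cite{Ko,EM,Es}. We disprove it in Theorem~\ref{thm:counter}, and we prove it in Theorem~\ref{thm:sigma} for every graph with no label $4$. We do not obtain a criterion for all graphs in which the label $4$ occurs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Artin-Tits groups}
Let $\Gamma=(V,E,\ell)$ be a finite simplicial graph with labels $\ell:E\to\ZZ_{>1}$. The group $A_\Gamma$ is generated by $V$, with one relation $vwv\cdots=wvw\cdots$, having $\ell(e)$ letters on each side, for each edge $e=\{v,w\}$. Adding the relations $v^2=1$ gives the Coxeter group $W_\Gamma$. For $w\in W_\Gamma$ we write $|w|$ for its length and $\hat w\in A_\Gamma$ for the element represented by any reduced word for $w$.

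A subset $X\subset V$ is \emph{spherical} if it generates a finite subgroup $W_X$ of $W_\Gamma$. The graph is \emph{even} if all labels are even, and of \emph{FC-type} if all cliques are spherical.

\subsection{The complex of spherical subsets}
The spherical subsets form a simplicial complex $\cF$, called the finite type flag complex in \cite{BCM}. We count $\emptyset$ as a simplex of dimension $-1$. A subcomplex is any family of simplices closed under taking subsets, and the family with no members is allowed. For a pair of subcomplexes, $\tilde H_*(F,F')$ is the homology of the $\KK$-chain complex with one generator $c_X$ for each $X\in F\setminus F'$. We put $X_v=X\setminus\{v\}$ and write $\langle X_v|X\rangle=\pm1$ for the incidence number.

\subsection{The Salvetti complex}
The Salvetti complex $\Sal(\Gamma)$ has fundamental group $A_\Gamma$ and one cell of dimension $|X|$ for each $X\in\cF$ \cite{Sal}. It is aspherical for graphs of FC-type \cite{CD}. It is also aspherical when every irreducible spherical subset has at most two elements \cite{Ch}, and this covers all even graphs. According to \cite{OAI} it is always aspherical.

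In \S\S\ref{sec:complex}--\ref{sec:torsion}, statements about $H_{k+1}(A^\chi_\Gamma;\KK)$ assume that $\Sal(\Gamma)$ is aspherical or that $k\leq0$. Without this assumption they hold verbatim for the homology of the cover of $\Sal(\Gamma)$ associated with $A^\chi_\Gamma$.

\subsection{Artin kernels and the equivariant complex}
Fix an epimorphism $\chi:A_\Gamma\to\ZZ$ and put $m_v=\chi(v)$. The ends of an edge with odd label have the same value. For $X\in\cF$ define
\[
\bW_X(t,u)=\sum_{w\in W_X}(-u)^{|w|}\,t^{\chi(\hat w)}\in\Lambda[u].
\]
This polynomial is non-zero over every field, since its value at $u=0$ is $1$. If $Y\subset X$, then
\begin{equation}\label{eq:Q}
\bW_X=Q_{X,Y}\,\bW_Y,
\end{equation}
where $Q_{X,Y}\in\Lambda[u]$ is the same sum taken over the shortest representatives of the cosets in $W_X/W_Y$.

Let $C^\chi_k$ be the free $\Lambda$-module on symbols $\sigma_X$, with $X\in\cF$ of dimension $k$. By \cite{Sal,DS}, the cellular chain complex of the cover associated with $A_\Gamma^\chi$, shifted by one degree, is $C^\chi_*$ with differential
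\begin{equation}\label{eq:boundary}
\partial\sigma_X=\sum_{v\in X}\langle X_v|X\rangle\,Q_{X,X_v}(t,1)\,\sigma_{X_v}.
\end{equation}
Thus $H_{k+1}(A^\chi_\Gamma;\KK)=H_k(C^\chi_*)$.

The polynomial $\bW_X$ is the product of those of the irreducible components of $X$, which were computed by Macdonald \cite{Mac}. Write $[d]_\mu=1+\mu+\dots+\mu^{d-1}$. If all generators of an irreducible $W_X$ are conjugate, then $\bW_X=\prod_i[d_i]_q$, where the $d_i$ are the $|X|$ degrees of $W_X$ and $q=-ut^{m_v}$ for $v\in X$. Otherwise there are two conjugacy classes of generators, giving two values $q,q'$ of $-ut^{m_v}$, and $\bW_X$ is
\begin{equation}\label{eq:mac}
\begin{array}{ll}
\mathbb I_2(2n):&[2]_q\,[2]_{q'}\,[n]_{qq'},\\[2pt]
\mathbb B_n:&\prod_{i=0}^{n-1}[i+1]_q\,[2]_{q^iq'},\\[2pt]
\mathbb F_4:&[2]_q[3]_q\,[2]_{q'}[3]_{q'}\,[2]_{qq'}[2]_{(qq')^2}[2]_{(qq')^3}\,[2]_{q^2q'}[2]_{qq'^2}.
\end{array}
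\end{equation}
In type $\mathbb B_n$, the value $q$ belongs to the generators of $\mathbb A_{n-1}$. We call these the \emph{standard factors} of $\bW_X$. Each has the form $[d]_\mu$ with $\mu=(-u)^at^b$, $a\geq1$ and $b\in\ZZ$.

\section{The homology with coefficients in an arbitrary field}\label{sec:complex}

\subsection{The resonance order}
The difficulty with general characters and fields is that $\bW_X(t,1)$ may vanish. The variable $u$ records how it vanishes.

\begin{dfn}
Write $\bW_X=(1-u)^{\rho(X)}U_X$, where $U_X\in\Lambda[u]$ and $U_X(t,1)\neq0$. We call $\rho(X)$ the \emph{resonance order} of $X$, and we put $\p_X=U_X(t,1)\in\Lambda$.
\end{dfn}

Both can be read from the standard factors. Up to a non-zero constant,
\begin{equation}\label{eq:explicit}
\p_X=\prod_{b\neq0}[d]_{(-1)^at^b},\qquad\text{and}\qquad\rho(X)=\sum_{b=0}\ord_{u=1}[d]_{(-u)^a}.
\end{equation}
In particular all roots of $\p_X$ are roots of unity.

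\begin{lem}\label{lem:rho}
If $Y\subset X\in\cF$, then $\rho(Y)\leq\rho(X)$ and $\p_Y$ divides $\p_X$. Moreover,
\[
Q_{X,Y}(t,1)=\begin{cases}\p_X/\p_Y&\text{if }\rho(Y)=\rho(X),\\0&\text{otherwise.}\end{cases}
\]
\end{lem}

\begin{proof}
Write $Q_{X,Y}=(1-u)^cU$ with $U(t,1)\neq0$. Since $\Lambda$ is a domain, \eqref{eq:Q} gives $\rho(X)=c+\rho(Y)$ and $\p_X=U(t,1)\,\p_Y$.
\end{proof}

It follows that $\cF^\nu=\{X\in\cF\mid\rho(X)\leq\nu\}$ is a subcomplex, and that \eqref{eq:boundary} becomes
\begin{equation}\label{eq:split}
\partial\sigma_X=\sum_{v\in X,\ \rho(X_v)=\rho(X)}\langle X_v|X\rangle\,\frac{\p_X}{\p_{X_v}}\,\sigma_{X_v}.
\end{equation}
So $C^\chi_*$ is a direct sum of subcomplexes, one for each value of $\rho$.

\subsection{The weight filtration}
Let $f\in\KK[t]$ be monic and irreducible, with $f\neq t$. The \emph{weight} $\omega_f(X)$ is the multiplicity of $f$ in $\p_X$. This extends the weights used in \cite{SV,BCM}. By Lemma~\ref{lem:rho},
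\[
\cF^\nu_{f,i}=\cF^{\nu-1}\cup\{X\in\cF\mid\rho(X)=\nu,\ \omega_f(X)\leq i\}
\]
is a subcomplex. It equals $\cF^{\nu-1}$ for $i<0$ and $\cF^\nu$ for large $i$. As in persistent homology \cite{ZC}, we form the graded $\KK[\tau]$-module
\[
M^\nu_k(f)=\bigoplus_{i\geq0}\tilde H_k(\cF^\nu_{f,i},\cF^{\nu-1}),
\]
on which $\tau$ acts in degree one through the maps induced by inclusion.

\begin{prop}\label{prop:local}
Let $\mathcal O$ be the localization of $\Lambda$ at $(f)$, regarded as a $\KK[\tau]$-algebra by $\tau\mapsto f$. Then
\[
H_{k+1}(A^\chi_\Gamma;\KK)\otimes_\Lambda\mathcal O\cong\bigoplus_{\nu\geq0}M^\nu_k(f)\otimes_{\KK[\tau]}\mathcal O.
\]
\end{prop}

\begin{proof}
Let $D^{\nu}_i$ be the chain complex of the pair $(\cF^\nu_{f,i},\cF^{\nu-1})$, and put $R=\bigoplus_{\nu,i\geq 0}\tau^iD^\nu_i$. This is a complex of $\KK[\tau]$-modules with $H_k(R)=\bigoplus_\nu M^\nu_k(f)$. It is free on the elements $b_X=\tau^{\omega_f(X)}c_X$, $X\in\cF$, and its differential is
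\[
b_X\mapsto\sum_{v\in X,\ \rho(X_v)=\rho(X)}\langle X_v|X\rangle\,\tau^{\omega_f(X)-\omega_f(X_v)}\,b_{X_v}.
\]
Write $\p_X=\eta_Xf^{\omega_f(X)}$, where $\eta_X$ is a unit of $\mathcal O$. By \eqref{eq:split}, the map $\sigma_X\mapsto b_X\otimes\eta_X$ is an isomorphism of complexes $C^\chi_*\otimes_\Lambda\mathcal O\to R\otimes_{\KK[\tau]}\mathcal O$. The ring $\mathcal O$ is torsion-free, hence flat, over both $\Lambda$ and $\KK[\tau]$. Taking homology gives the result.
\end{proof}

\subsection{The module structure}
Let $\TT$ be the set of polynomials $f$ as above that divide some $\p_X$. For $i\leq j$ define
\[
\beta^f_k(i,j)=\sum_{\nu\geq0}\rk\Big(\tilde H_k(\cF^\nu_{f,i},\cF^{\nu-1})\to\tilde H_k(\cF^\nu_{f,j},\cF^{\nu-1})\Big).
\]

\begin{teo}\label{thm:main}
For every graph $\Gamma$, epimorphism $\chi$ and field $\KK$, the decomposition \eqref{eq:main} holds, with the value of $r_k$ given there. The multiplicities are determined by
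\begin{equation}\label{eq:mult}
r_k+\sum_{j\geq s}n_{k,j}(f)=\sum_{i\geq0}\Big(\beta^f_k(i,i+s-1)-\beta^f_k(i-1,i+s-1)\Big),\qquad s\geq1.
\end{equation}
Moreover, if $n_{k,j}(f)\neq0$, then $j=\omega_f(X)-\omega_f(Y)$ for some $X,Y\in\cF$ with $|X|=k+2$, $|Y|=k+1$ and $\rho(X)=\rho(Y)$.
\end{teo}

\begin{proof}
The module $M^\nu_k(f)$ is graded and finitely generated. Hence it is a direct sum of modules $\tau^i\KK[\tau]$ and $\tau^i\KK[\tau]/(\tau^{i+j})$ with $j\geq1$. After tensoring with $\mathcal O$, these become $\mathcal O$ and $\mathcal O/(f^j)$.

The number of free summands is the dimension of $M^\nu_k(f)$ in large degree, which is $\dim_\KK\tilde H_k(\cF^\nu,\cF^{\nu-1})$. If $f\notin\TT$, all weights are zero and all summands are free. Proposition~\ref{prop:local} now gives \eqref{eq:main}, with $n_{k,j}(f)$ equal to the total number of torsion summands of length $j$ in the modules $M^\nu_k(f)$.

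The number $\beta^f_k(i,j)$ counts the summands that are generated in degree at most $i$ and are non-zero in degree $j$. So the $i$-th term on the right of \eqref{eq:mult} counts the summands generated in degree exactly $i$ that are free or have length at least $s$. This proves \eqref{eq:mult}.

Finally, suppose $\tau^i\KK[\tau]/(\tau^{i+j})$ is a summand of $M^\nu_k(f)$. Then a new $k$-cycle appears at step $i$ of the filtration, and a new $k$-boundary appears at step $i+j$. So there are a $k$-simplex of weight $i$ and a $(k+1)$-simplex of weight $i+j$, both of resonance order $\nu$.
\end{proof}

\begin{obs}
Under the four hypotheses of \cite{BCM} one has $\rho\equiv0$, and the weight filtration is the one that defines the multiplicity spectral sequence of that paper. Theorem~\ref{thm:main} then computes the same numbers as \cite[Theorem 5.7]{BCM}.
\end{obs}

\begin{exam}\label{ex:charp}
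Let $\Gamma$ be a path with three vertices and labels $2$. Let $\chi$ take the values $1,p^a,1$ along it, and let $\KK$ have characteristic $p$. Then $\rho\equiv0$ and $\TT=\{t-1\}$. The vertices have weights $1,p^a,1$ and both edges have weight $p^a+1$. Hence
\[
H_1(A^\chi_\Gamma;\KK)\cong\Lambda/(t-1)\oplus\Lambda/(t-1)^{p^a}.
\]
So in positive characteristic the size of Jordan blocks is not bounded in terms of $k$. The example also shows that the semisimplicity at $t=1$ asserted in the proof of \cite[Theorem 3.9]{BCM} needs a restriction on the characteristic.
\end{exam}

\section{The free part in the resonant case}\label{sec:free}
A vertex is \emph{dead} if $m_v=0$ and \emph{living} otherwise. An edge $\{v,w\}$ is \emph{$\KK$-dead} if it has even label $2n$, with $m_v+m_w=0$ and $n=0$ in $\KK$.

\begin{cor}\label{cor:h1}
Let $\Gamma_0$ be the graph formed by the living vertices and the edges between them that are not $\KK$-dead. Let $\Gamma_1$ be the graph formed by the dead vertices and the edges between them with odd label. The rank of $H_1(A^\chi_\Gamma;\KK)$ is $\dim_\KK\tilde H_0(\Gamma_0)$ plus the number of components of $\Gamma_1$ that have no living neighbor in $\Gamma$.
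\end{cor}

\begin{proof}
We apply \eqref{eq:explicit}. The $1$-skeleton of $\cF^0$ is $\Gamma_0$, and dead vertices have $\rho=1$. An edge containing a dead vertex has $\rho=1$ exactly when it lies in $\Gamma_1$ or its other end is living. So $\tilde H_0(\cF^1,\cF^0)$ has a basis indexed by the components in the statement. There are no vertices with $\rho>1$.
\end{proof}

For even graphs the splitting can be refined. Given $X\in\cF$, let $X^\circ$ consist of the vertices of $X$ that are dead or lie on a $\KK$-dead edge contained in $X$. For $\Delta\in\cF$ with $\Delta^\circ=\Delta$, put
\[
L_\Delta=\{Y\subset V\setminus\Delta\mid Y\cup\Delta\in\cF,\ (Y\cup\Delta)^\circ=\Delta\}.
\]

\begin{cor}\label{cor:even}
If $\Gamma$ is even, then
\[
r_k=\sum_{\Delta^\circ=\Delta}\dim_\KK\tilde H_{k-|\Delta|}(L_\Delta),
\]
and $\beta^f_k(i,j)$ is the sum over the same $\Delta$ of the ranks of the maps $\tilde H_{k-|\Delta|}(L_{\Delta,i})\to\tilde H_{k-|\Delta|}(L_{\Delta,j})$, where $L_{\Delta,i}=\{Y\in L_\Delta\mid\omega_f(Y\cup\Delta)\leq i\}$.
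\end{cor}

\begin{proof}
For $X\in\cF$ we have
\[
\bW_X=\prod_{v\in X}(1-ut^{m_v})\prod_{e=\{v,w\}\subset X}[\ell(e)/2]_{u^2t^{m_v+m_w}}.
\]
The factors that vanish at $u=1$ are those of the dead vertices and the $\KK$-dead edges. Hence $\rho(X_v)=\rho(X)$ if and only if $v\notin X^\circ$, and in that case $(X_v)^\circ=X^\circ$. So the direct sum of the chain complexes of the pairs $(\cF^\nu,\cF^{\nu-1})$ splits according to $\Delta=X^\circ$. The summand for $\Delta$ is the augmented chain complex of $L_\Delta$, shifted by $|\Delta|$.
\end{proof}

For graphs of FC-type, the rank $r_k$ was already computed in \cite{BCM2}. For graphs that are not even, resonance can occur without any dead vertex or edge.

\begin{exam}
Take type $\mathbb B_3$, with labels $3,4,2$ on the edges $v_1v_2$, $v_2v_3$, $v_1v_3$. Let $\chi$ have values $(1,1,-2)$ and let $\KK=\QQ$. The only standard factor with $b=0$ is $[2]_{q^2q'}=1-u^3$. So $\cF^0$ is the boundary of a triangle, whose interior has $\rho=1$. For $f=t-1$ the vertices have weight $1$ and the edges have weights $1,2,2$. For the other two elements of $\TT$, all the graphs $\cF^0_{f,i}$ with $i\geq0$ are connected. Theorem~\ref{thm:main} gives $H_1\cong\Lambda/(t-1)$ and $H_2\cong H_3\cong\Lambda$.
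\end{exam}

\section{Torsion in characteristic zero}\label{sec:torsion}
In this section $\KK$ has characteristic zero. A summand $\Lambda/f^j$ then corresponds to Jordan blocks of $t$ of size $j$, one for each root of $f$.

\subsection{Bounds for the weights}
Let $\epsilon(X)$ be the number of even degrees of $W_X$. The only irreducible types having an odd degree are $\mathbb A_n$, $\mathbb D_n$ with $n$ odd, $\mathbb E_6$, and $\mathbb I_2(n)$ with $n$ odd. They have $\lceil n/2\rceil$, $n-1$, $4$ and $1$ even degrees respectively. Therefore $|X|/2\leq\epsilon(X)\leq|X|$, and $\epsilon(X)=|X|$ if $\Gamma$ is even.

\begin{lem}\label{lem:weights}
For all $X\in\cF$ and $f\in\TT$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\omega_f(X)\leq|X|$;
\item $\rho(X)+\omega_{t-1}(X)=\epsilon(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ be a root of $f$. Each factor of $\p_X$ in \eqref{eq:explicit} has simple roots. So $\omega_f(X)$ is the number of standard factors with $b\neq0$ that vanish at $(t,u)=(\zeta,1)$. For (i) it is thus enough to show that, for $X$ irreducible, at most $|X|$ standard factors vanish at any non-zero values of $q,q'$. Recall that $[d]_\mu=0$ if and only if $\mu^d=1$ and $\mu\neq1$.

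If there is one conjugacy class of generators, there are only $|X|$ factors. In type $\mathbb I_2(2n)$, the first two factors vanish together only if $qq'=1$, and then the third does not vanish.

In type $\mathbb B_n$, no factor $[i+1]_q$ vanishes unless $q$ has finite order $d\geq2$. In that case at most $\lfloor n/d\rfloor+\lceil n/d\rceil\leq n$ factors vanish in total.

In type $\mathbb F_4$, suppose first that $qq'=-1$. The last two factors are then $1-q$ and $1-q'$. At most one of $[2]_q$, $[3]_q$, $1-q$ vanishes, and the same holds for $q'$. Exactly two of the three factors in $qq'$ vanish, so the total is at most four. Suppose now that $qq'\neq-1$. At most one factor vanishes in each of the three groups depending on $q$, on $q'$ and on $qq'$. A total of five would require $q^2q'=qq'^2=-1$, that is, $q=q'$ and $q^3=-1$. It would also require $[2]_q[3]_q=0$, which forces $q=-1$. But then $qq'=1$ and no factor in $qq'$ vanishes. This proves (i).

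For (ii), a standard factor that vanishes at $(t,u)=(1,1)$ contributes $1$ to $\omega_{t-1}(X)$ if $b\neq0$, and $1$ to $\rho(X)$ if $b=0$. The other factors contribute to neither. Each standard factor has simple roots in $u$ when $t=1$. So $\rho(X)+\omega_{t-1}(X)$ is the order at $u=1$ of $\bW_X(1,u)=\prod_i[d_i]_{-u}$, which is $\epsilon(X)$.
\end{proof}

\subsection{The size of the Jordan blocks}

\begin{teo}\label{thm:jordan}
Let $\Gamma$ and $\chi$ be arbitrary, let $\KK$ have characteristic zero, and let $k\geq0$. The Jordan blocks of $t$ on the torsion of $H_{k+1}(A^\chi_\Gamma;\KK)$ have size at most $k+2$. Those with eigenvalue $1$ have size at most $\lfloor(k+3)/2\rfloor$, and size $1$ if $\Gamma$ is even.

For every $k$, the first bound is attained at every root of unity other than $1$, and the second bound is attained as well.
\end{teo}

\begin{proof}
Let $n_{k,j}(f)\neq0$ and take $X,Y$ as in Theorem~\ref{thm:main}. Then $j\leq\omega_f(X)\leq k+2$. If $f=t-1$, then since $\rho(X)=\rho(Y)$,
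\[
j=\epsilon(X)-\epsilon(Y)\leq k+2-\lceil(k+1)/2\rceil=\lfloor(k+3)/2\rfloor.
\]
If $\Gamma$ is even, then $\epsilon(X)-\epsilon(Y)=1$.

For sharpness, let $S$ be the $k$-sphere obtained as the join of $k+1$ pairs of points $a_i^\pm$, $0\leq i\leq k$. Take the cone over $S$ with apex $c$, and subdivide the edges at $c$ one after another. Edge subdivisions preserve flagness, so the result $B$ is a flag $(k+1)$-ball with boundary $S$. No simplex of $B$ containing $c$ meets $S$. The only chain of $B$ whose boundary is the fundamental cycle $[S]$ is the fundamental chain of $B$, and it involves $(k+1)$-simplices containing $c$. Let $\Gamma$ be the $1$-skeleton of $B$. We label it in two ways. In both, $\Gamma$ is of FC-type, $\cF=B$ and $\rho\equiv0$.

First let all labels be $2$, and put $m_v=1$ on $S$ and $m_v=d>1$ elsewhere. If $f$ divides the $d$-th cyclotomic polynomial, then $\omega_f(X)$ is the number of vertices of $X$ outside $S$. So $[S]$ defines an element of $M^0_k(f)$ of degree $0$ whose annihilator is $(\tau^{k+2})$.

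Next give the label $3$ to the edges $\{a_{2i}^\pm,a_{2i+1}^\pm\}$, for all choices of signs, and the label $2$ to the others. Put $m_v=1$ for all $v$. The edges with label $3$ in a clique are pairwise disjoint, so every clique is spherical. The top simplices of $S$ have $\omega_{t-1}=\lceil(k+1)/2\rceil$, while the top simplices of $B$ containing $c$ have $\omega_{t-1}=k+2$. So $[S]$ defines an element of $M^0_k(t-1)$ whose annihilator is $(\tau^{\lfloor(k+3)/2\rfloor})$.

In both cases Proposition~\ref{prop:local} gives a block of the required size.
\end{proof}

\section{Finite generation of Artin kernels}\label{sec:fg}
Here no asphericity is needed, and we allow non-zero real characters $\chi:A_\Gamma\to\RR$. By definition, $[\chi]\in\Sigma^1(A_\Gamma)$ if the elements with $\chi\geq0$ span a connected subgraph of the Cayley graph. An integral character has finitely generated kernel if and only if $[\chi]$ and $[-\chi]$ lie in $\Sigma^1(A_\Gamma)$ \cite{BNS}. These two conditions are equivalent, because inverting the generators defines an automorphism of $A_\Gamma$.

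An edge $\{v,w\}$ is \emph{dead} if its label is even and at least $4$, and $\chi(v)+\chi(w)=0$. The \emph{living subgraph} $\Liv^\chi$ consists of the living vertices and the edges between them that are not dead. It is \emph{dominant} if every dead vertex has a living neighbor. The $\Sigma^1$-conjecture \cite{AK} states that $[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $\Liv^\chi$ is connected and dominant. It is known that this condition is sufficient and that dominance is necessary \cite{MMV}. What is at stake is the necessity of connectedness.

\subsection{A counterexample}

\begin{teo}\label{thm:counter}
Let $\Gamma_1,\Gamma_2$ be disjoint connected graphs with all labels $2$. Choose vertices $x_1\neq x_2$ in $\Gamma_1$ and $y_1\neq y_2$ in $\Gamma_2$. Form $\Gamma$ by adding the four edges $\{x_i,y_j\}$, with label $6$ on $\{x_2,y_2\}$ and label $4$ on the other three. Let $\chi$ be $1$ on the vertices of $\Gamma_1$ and $-1$ on those of $\Gamma_2$. Then $\Liv^\chi=\Gamma_1\sqcup\Gamma_2$ is disconnected, but $A^\chi_\Gamma$ is finitely generated. Hence the $\Sigma^1$-conjecture is false.
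\end{teo}

\begin{proof}
Let $N_i$ be the kernel of $\chi$ on the subgroup generated by $\Gamma_i$. It is finitely generated because $\Gamma_i$ is connected \cite{BB}. Put
\[
T=\langle N_1,N_2,y_1x_1\rangle,\qquad T'=\langle N_1,N_2,x_1y_1\rangle.
\]
The element $x_1$ normalizes $N_1$, and $x_1N_2x_1^{-1}=(x_1y_1)N_2(x_1y_1)^{-1}$. Therefore $x_1Tx_1^{-1}=T'$.

We claim that $T=T'$. Put $h=y_1x_1$, $\alpha=x_1^{-1}x_2\in N_1$ and $\beta=y_2y_1^{-1}\in N_2$. Each product $x_iy_j=(x_ix_1^{-1})(x_1y_1)(y_1^{-1}y_j)$ lies in $T'$. The relations $(x_iy_j)^n=(y_jx_i)^n$ of the four new edges then show that $T'$ contains
\[
h^2,\qquad(h\alpha)^2,\qquad(\beta h)^2,\qquad(\beta h\alpha)^3.
\]
So $T'$ contains $h\alpha h^{-1}=(h\alpha)^2\alpha^{-1}h^{-2}$ and $h\beta h^{-1}=\beta^{-1}(\beta h)^2h^{-2}$. Now
\[
(\beta h\alpha)^3=\beta\cdot(h\alpha\beta h^{-1})\cdot h^2\cdot\alpha\beta\cdot h\cdot\alpha,
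\]
and the left side and all factors on the right other than $h$ lie in $T'$. Hence $h\in T'$, and $T\subset T'$. Exchanging the roles of $\Gamma_1$ and $\Gamma_2$ gives $T'\subset T$.

Thus $x_1$ normalizes $T$. Since $T$ and $x_1$ generate $A_\Gamma$, every element has the form $gx_1^n$ with $g\in T$. As $\chi(T)=0$ and $\chi(x_1)=1$, we conclude that $A^\chi_\Gamma=T$.
\end{proof}

If each $\Gamma_i$ is a single edge, then $\Gamma$ has four vertices and $A^\chi_\Gamma=\langle\alpha,\beta,h\rangle$. If each $\Gamma_i$ is a path of length two joining the chosen vertices, then $\Gamma$ has no triangles, so it is even and of FC-type. In particular the conjecture does not hold for all groups of FC-type, contrary to a remark in \cite[\S3.2]{BCM2}.

\subsection{A module over the Coxeter group}
The obstructions to finite generation in \cite{Ko,EM,Es} come from homology with abelian coefficient systems. We replace these by a module over the Coxeter group.

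Let $W$ be a Coxeter group whose generators are divided into two \emph{sides} $V_1,V_2$. A \emph{cross pair} consists of one generator from each side, and it is a \emph{cross edge} if their product has finite order. Assume that for every cross edge this order is even and at least $6$.

For a pair of generators $e=\{a,b\}$, each $w\in W$ factors as $w=gw_e$, where $g$ is the shortest element of $wW_e$ and $|w|=|g|+|w_e|$. Put $\lambda_e(w)=\lambda_{ab}(w)=|w_e|$. A generator $s$ is a \emph{descent} of $w$ if $|ws|<|w|$. A generator in $e$ is a descent of $w$ if and only if it is a descent of $w_e$ \cite[\S2.4]{BjB}. Since $W_e$ is dihedral, we obtain the following facts, which we use repeatedly.
\begin{enumerate}[label=(D\arabic*)]
\item If $a$ is a descent of $w$ and $\lambda_{ab}(w)\geq2$, then $b$ is a descent of $wa$ and $\lambda_{ab}(wa)=\lambda_{ab}(w)-1$.
\item If $a\neq b$ are descents of $w$, then $\lambda_{ab}(w)$ is the order of $ab$. In particular $b$ is a descent of $wa$, and $\lambda_{ab}(w)\geq6$ if $\{a,b\}$ is a cross pair.
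\end{enumerate}
Call $w$ \emph{bad} if $\lambda_e(w)\geq3$ for two different cross pairs $e$. Call $w$ a \emph{fork} if it has descents $a\neq b$ on one side such that each of $wa$ and $wb$ has a descent on the other side.

\begin{lem}\label{lem:fork}
There are no bad elements and no forks.
\end{lem}

\begin{proof}
We first show that a fork $w$ yields a shorter bad element. Let $c$ and $d$ be descents of $wa$ and $wb$, respectively, on the other side. The element $wa$ has descents $b$ and $c$. So $c$ is a descent of $wab$, and $\lambda_{bc}(wab)\geq5$. Similarly $\lambda_{ad}(wba)\geq5$. If $a$ and $b$ commute, then $wab=wba$ is bad. If they do not, then $a$ is also a descent of $wab$. Hence $\lambda_{ac}(wab)\geq6$, and again $wab$ is bad.

Next we show that a bad element $w$ yields a fork that is no longer than $w$. Let the two cross pairs be $\{s,c\}$ and $\{s',c'\}$, where $s$ and $s'$ are descents of $w$. If $s\neq s'$ lie on the same side, then $w$ is a fork. If $s=s'$, then $ws$ has descents $c\neq c'$, and $s$ is a descent of both $wsc$ and $wsc'$. So $ws$ is a fork. If $s$ and $s'$ lie on different sides, then $\lambda_{ss'}(w)\geq6$. One of the two given pairs, say $\{s,c\}$, differs from $\{s,s'\}$, and the previous case applies to these two pairs.

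The lemma follows by induction on length.
\end{proof}

\begin{lem}\label{lem:two}
Let $e=\{x,y\}$ be a cross pair, let $g$ be the shortest element of $gW_e$, and put $w=gyx$. If $e'\neq e$ is a cross pair with $\lambda_{e'}(w)\geq2$, then $e'=\{x,y'\}$, where $y'$ is a descent of both $gy$ and $g$.
\end{lem}

\begin{proof}
Let $s\in e'$ be a descent of $w$. Note that $x$ is a descent of $w$, that $y$ is not, and that $y$ is a descent of $wx=gy$.

If $s\neq x$ lies on the side of $x$, then $w$ is a fork. If $s$ lies on the side of $y$, then $s\neq y$ and $\lambda_{xs}(w)\geq6$. Then $wx$ has descents $s$ and $y$, so $wxs$ has descents $x$ and $y$. This gives $\lambda_{xy}(wxs)\geq6$ and $\lambda_{xs}(wxs)\geq4$, so $wxs$ is bad. Both cases contradict Lemma~\ref{lem:fork}.

Hence $s=x$ and $e'=\{x,y'\}$ with $y'\neq y$. By (D1), $y'$ is a descent of $gy$. By (D2), it is a descent of $g$.
\end{proof}

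For a cross edge $e=\{x,y\}$ with $x\in V_1$, let $z_e=xy$ have order $2n$, and put $\theta_e=1+z_e+\dots+z_e^{n-1}\in\QQ W$.

\begin{prop}\label{prop:ideal}
The left ideal $I$ of $\QQ W$ generated by the elements $\theta_e$ is proper.
\end{prop}

\begin{proof}
Suppose that $1=\sum_ea_e\theta_e$ with $a_e\in\QQ W$. Split each $a_e\theta_e$ along the left cosets of $\langle z_e\rangle$, and call the non-zero pieces \emph{blocks of type $e$}. An element of $W$ lies in the support of at most one block of each type.

Consider a block of type $e=\{x,y\}$, and put $z=z_e$. It has the form $h\varphi(z)$, where $\varphi$ is a non-zero multiple of $\theta_e$ in $\QQ[z]/(z^{2n}-1)$. The polynomial $\theta_e$ divides $z^{2n}-1$ and has degree $n-1\geq2$. So the support of the block is not contained in any set $\{h',h'z\}$. Let $g$ be the shortest element of $hW_e$. The elements of $h\langle z\rangle$ with $\lambda_e\leq2$ form one of the two sets
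\[
\{gx,gy\}=\{gx,gxz\},\qquad\{gyx,g,gxy\}=\{gz^{-1},g,gz\}.
\]
Therefore either the longest elements of the support have $\lambda_e\geq3$, or they are exactly $gxy$ and $gyx$. In the second case we say that the block is \emph{short}, with \emph{base} $g$.

Let $L\geq2$ be the greatest length that occurs in the support of any block. Call a block \emph{top} if its support reaches length $L$. An element $w$ of length $L$ in the support of a block must cancel in the sum. So it lies in at least two top blocks, of different types $e,e'$, and $\lambda_e(w),\lambda_{e'}(w)\geq2$. Since $w$ is not bad, one of the two blocks is short. Thus short top blocks exist.

Take any short top block, of type $\{x,y\}$ and with base $g$. Each of $gyx$ and $gxy$ lies in a second top block. Applying Lemma~\ref{lem:two} to both elements shows that
\begin{equation}\label{eq:both}
\text{the base of a short top block has descents on both sides.}
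\end{equation}
By the same lemma, a second block containing $w=gyx$ has type $e'=\{x,y'\}$, where $y'\neq y$ is a descent of $gy$. So $gy$ has descents $y$ and $y'$, and $(gy)y=g$ has a descent on the side of $x$. As $gy$ is not a fork, $g'=gyy'$ has no descent on the side of $x$. In particular neither $x$ nor $y'$ is a descent of $g'$. Hence $g'$ is the shortest element of $wW_{e'}$, and $w=g'y'x$ has $\lambda_{e'}(w)=2$. The second block is therefore a short top block with base $g'$, which contradicts \eqref{eq:both}.
\end{proof}

\subsection{Graphs without the label $4$}

\begin{teo}\label{thm:sigma}
Let $\Gamma$ be any labeled graph and $\chi:A_\Gamma\to\RR$ a non-zero character. Suppose that the living vertices can be divided into non-empty sets $V_1,V_2$ so that every edge between $V_1$ and $V_2$ is dead and has label at least $6$. Then $[\chi]\notin\Sigma^1(A_\Gamma)$.

In particular, the $\Sigma^1$-conjecture holds for every graph with no label $4$.
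\end{teo}

\begin{proof}
Let $W$ be the Coxeter group of the subgraph induced on $V_1\cup V_2$. Edges between dead and living vertices have even labels, so there is a homomorphism $A_\Gamma\to W$, $g\mapsto\bar g$, that kills the dead vertices. Let $\QQ[\RR]$ be the group algebra of $\RR$, with basis $\{t^a\}_{a\in\RR}$. Put
\[
M=(\QQ W/I)\otimes_\QQ\QQ[\RR],
\]
and let $g\in A_\Gamma$ act on $M$ as $\bar g\otimes t^{\chi(g)}$. The class $\xi$ of $1\otimes1$ is non-zero by Proposition~\ref{prop:ideal}.

We claim that there is a crossed homomorphism $c:A_\Gamma\to M$, so that $c(gh)=c(g)+g\,c(h)$, with
\[
c(v)=(v-1)\xi\ \text{ for }v\in V_2,\qquad c(v)=0\ \text{ for }v\in V\setminus V_2.
\]
These values define $c$ on the free group, and we must check the relations. For an edge disjoint from $V_2$, the map $c$ vanishes on both sides of the relation. For an edge disjoint from $V_1$, it agrees on both sides with $g\mapsto(g-1)\xi$, because dead vertices act trivially.

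There remain the cross edges $e=\{x,y\}$, with $x\in V_1$ and label $2n$. Since $\chi(xy)=0$, the elements $xy$ and $yx$ act as $z_e$ and $z_e^{-1}$. Put $\theta'_e=1+z_e^{-1}+\dots+z_e^{1-n}=z_e^{1-n}\theta_e$. The operators $\theta_e$ and $\theta'_e$ have the same kernel in $M$. This kernel is invariant under $x$ and $y$, since $\bar x$ and $\bar y$ conjugate $\theta_e$ to $\theta'_e$. It contains $\xi$, and hence it contains $c(xy)$ and $c(yx)$. Thus
\[
c((xy)^n)=\theta_e\,c(xy)=0=\theta'_e\,c(yx)=c((yx)^n),
\]
which proves the claim.

Suppose that $[\chi]\in\Sigma^1(A_\Gamma)$. Then every $g$ with $\chi(g)\geq0$ is a product $s_1\cdots s_N$ of generators and their inverses in which all initial segments have $\chi\geq0$. So $c(g)=\sum_is_1\cdots s_{i-1}\,c(s_i)$ involves only powers $t^a$ with $a\geq-\max_v|\chi(v)|$.

Choose $y\in V_2$, and let $x$ be an element of $V_1$, or the inverse of one, with $\chi(x)>0$. Given $i>0$, choose $j$ so that $g=x^{-i}yx^j$ has $\chi(g)\geq0$. Then $c(g)=x^{-i}(y-1)\xi$. Since $\chi(y)\neq0$, the coefficient of $t^{-i\chi(x)}$ in $c(g)$ is non-zero. For large $i$ this is a contradiction.

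For the last assertion, suppose that $\Gamma$ has no label $4$ and that $\Liv^\chi$ is disconnected. Apply the first part with $V_1$ the vertex set of one component and $V_2$ the remaining living vertices.
\end{proof}

\begin{exam}
Consider the four-vertex graph of Theorem~\ref{thm:counter}, and the graph obtained from it by changing the labels $4,4,4,6$ to $6,6,6,8$. Use the same character on both. The two living subgraphs coincide. By Corollary~\ref{cor:h1}, both kernels have finite-dimensional first homology over every field. Nevertheless the first kernel is generated by three elements, while the second is not finitely generated, by Theorem~\ref{thm:sigma}.
\end{exam}

\end{document}
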